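\documentclass{amsproc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\title[Simple Lebesgue spectrum]{Simple Lebesgue spectrum in rank one and in every orbit equivalence class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a probability preserving rank one transformation with simple Lebesgue spectrum. We also show that every ergodic non-singular transformation of a non-atomic space is orbit equivalent to one with simple Lebesgue spectrum, and that product odometers of each of the types $\mathrm{II}_\infty$ and $\mathrm{III}_\lambda$, $0\le\lambda\le1$, can have this spectrum.
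\end{abstract}
\maketitle

\section{Introduction}

Our aim is to show that neither rank one nor any orbit equivalence invariant prevents an ergodic transformation from having simple Lebesgue spectrum. Transformations will be invertible and non-singular, and will act on non-atomic standard $\sigma$-finite measure spaces $(X,\mu)$. The unitary operator of $T$ is
$$U_Tf=\Big(\frac{d\mu\circ T}{d\mu}\Big)^{1/2}f\circ T,\qquad f\in L^2(X,\mu).$$
We say that an ergodic $T$ has \emph{simple Lebesgue spectrum} if, for some $f$, the vectors $U_T^nf$, $n\in\Z$, form an orthonormal basis of the orthogonal complement of the fixed vectors of $U_T$. If $\mu$ is an invariant probability, this complement consists of the functions of mean zero. If $T$ has no equivalent finite invariant measure, it is all of $L^2(X,\mu)$, because a fixed vector $f$ gives the invariant measure $|f|^2d\mu$.

\begin{theorem}\label{rankone}
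There is a probability preserving rank one transformation with simple Lebesgue spectrum.
\end{theorem}

\begin{theorem}\label{orbit}
Every ergodic non-singular transformation is orbit equivalent to one with simple Lebesgue spectrum.
\end{theorem}

A \emph{product odometer} is the addition of $1$, with carry, on $\prod_k\{0,\dots,m_k-1\}$ equipped with a non-atomic product measure of full support. These are the generalized odometers of \cite{AN}. They occur in every type $\mathrm{III}_\lambda$, $0\le\lambda\le1$ (see \cite{DS}).

\begin{theorem}\label{odometer}
Every product odometer of type $\mathrm{III}$, and every ergodic transformation of type $\mathrm{II}_\infty$, is orbit equivalent to a product odometer with simple Lebesgue spectrum.
\end{theorem}

El Abdalaoui and Nadkarni \cite{AN} found a two point extension of a product odometer whose spectrum has a Lebesgue component of multiplicity one, together with a singular component. They left open whether a non-dissipative product odometer must itself have singular spectrum; Theorem \ref{odometer} answers this. OpenAI \cite{OB} has recently constructed a volume preserving diffeomorphism of the three-torus with simple Lebesgue spectrum. Earlier preprints of el Abdalaoui \cite{A1,A2} present $L^1$-flat polynomials with coefficients $0,1$ and an infinite measure preserving rank one map with simple Lebesgue spectrum. We do not use these results. In view of them, the part of Theorem \ref{orbit} that we claim as new is type $\mathrm{III}$, which comprises all but two of the orbit equivalence classes. Theorem \ref{rankone} disproves, on a probability space, the conjecture of Klemes and Reinhold \cite{KR} that rank one transformations have singular spectrum (see also \cite{Bo,Ai}). For rank one flows see Prikhod'ko \cite{Pr}.

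We start from ideas in OpenAI's work on Littlewood polynomials \cite{OL}. There a function on an auxiliary torus is sampled along quadratic phases, block by block, and the blocks are chosen so that different characters occupy disjoint frequency intervals. The use of products of linear forms to adjust the widths also comes from \cite{OL}, and Lemma \ref{shapes} is an exact form of that device. What we add in Section 2 is that the coefficients of the characters may be arbitrary, subject to a symmetry, and may depend on the frequency. This lets us treat non-negative coefficients and the nearly equal gaps that a finite invariant measure requires. The packing we need is proved by a version of R\"odl's nibble \cite{Ro} with decreasing scales.

\section{Quadratic Phases and Characters with Disjoint Spectra}

Let $\T=\R/\Z$ and $e(t)=\exp(2\pi it)$, and let $\|\theta\|$ be the distance from $\theta\in\T$ to $0$. Tori carry Haar probability measure. We write $y(i)$ and $a(i)$ for the coordinates of $y\in\T^m$ and $a\in\Z^m$, and put $\chi_a(y)=e(a\cdot y)$. Given $y_0,\dots,y_{N-1}\in\T^m$ and a function $F$ on $\T^m$, put
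$$F^\sharp(\theta)=\frac1{\sqrt N}\sum_{n=0}^{N-1}F(y_n)e(n\theta).$$

Call $a\in\Z^m$ \emph{admissible} if $a(i)=\pm1$ for some $i\ge2$. Two admissible vectors are parallel only if they are equal or opposite. In this section $\Lambda=\{\pm a_1,\dots,\pm a_d\}$ is a set of $2d$ admissible vectors and $I\subset\T$ is a non-empty open arc.

\begin{proposition}\label{key}
Let $c_a$, $a\in\Lambda$, be continuous functions on $\T$ with $|c_{-a}(-\theta)|=|c_a(\theta)|$, and let $C=(\sum_a|c_a|^2)^{1/2}$. For each $N$ one can choose $y_0,\dots,y_{N-1}\in\T^m$ and a measurable partition $(E_a)_{a\in\Lambda}$ of $\T$ so that, as $N\to\infty$:
\begin{enumerate}[\rm(i)]
\item $\frac1N\sum_nF(y_n)\to\int F$ for every Riemann integrable $F$;
\item $y_{n+1}(1)-y_n(1)\in I$ for all but $o(N)$ values of $n$;
\item $\|\chi_a^\sharp1_{\T\setminus E_a}\|_2\to0$ and $\big\||c_a\chi_a^\sharp|-C1_{E_a}\big\|_2\to0$ for each $a\in\Lambda$.
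\end{enumerate}
\end{proposition}

By Parseval's identity, (i) gives $\|F^\sharp\|_2\to\|F\|_2$ for Riemann integrable $F$. From (iii) we get $|\sum_ac_a\chi_a^\sharp|\to C$ in $L^2(\T)$. The proof needs three lemmas, of which the first is classical.

\begin{lemma}\label{chirp}
For $\xi\in\R$ let
$$\Gamma_L(\theta;\xi)=\frac1{\sqrt L}\sum_{n=0}^{L-1}e\Big(n\theta+\xi\,\frac{n(n-L)}{2L}\Big).$$
As $L\to\infty$, $L^{-1/2}\Gamma_L(\theta;\xi)\to0$ for every $\xi$ and every $\theta\ne0$ in $\T$. If $0<|\xi|<1$, then $|\Gamma_L(\cdot\,;\xi)|\to|\xi|^{-1/2}1_{\{\|\theta\|\le|\xi|/2\}}$ in $L^2(\T)$.
\end{lemma}

\begin{proof}
The first assertion follows from van der Corput's second derivative test if $\xi\neq0$, and by summing a geometric progression if $\xi=0$. For the second, insert a weight $\varphi(n/L)$, where $0\le\varphi\in C_c^\infty(0,1)$. By Poisson summation the weighted sum is
$$\sqrt L\sum_{k\in\Z}\int\varphi(s)\,e\big(L[(\theta-k)s+\xi s(s-1)/2]\big)\,ds,\qquad|\theta|\le\tfrac12 .$$
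For $k\ne0$ the derivative of the bracket has modulus at least $|k|-(1+|\xi|)/2$. Two integrations by parts show that these terms contribute $O(L^{-3/2})$ in all. By stationary phase, the modulus of the term $k=0$ tends uniformly to $|\xi|^{-1/2}\varphi(\frac12-\theta/\xi)$. Removing the weight changes both the sum and this limit by $\|1-\varphi\|_{L^2(0,1)}+o(1)$ in $L^2(\T)$. Now let $\varphi\to1$.
\end{proof}

\begin{lemma}\label{shapes}
There are continuous maps $v_1,\dots,v_d:[0,1]^d\to\R^m$ such that $\prod_{j=1}^d|a_i\cdot v_j(W)|=W_i$ for all $i$ and all $W=(W_1,\dots,W_d)$.
\end{lemma}

\begin{proof}
The $a_i$ are pairwise non-parallel, so there are $u_j,u_j'\in\R^m$ with $a_j\cdot u_j=0$, $a_j\cdot u_j'=1$, and $a_i\cdot u_j\ne0$ for $i\ne j$. The map
$$\R^d\ni s\longmapsto\Big(\prod_ja_i\cdot(u_j+s_ju_j')\Big)_{i=1}^d$$
vanishes at $0$, where its derivative is diagonal and invertible. It therefore has a continuous local inverse $s(\cdot)$ defined on some cube $[0,\tau]^d$. Take $v_j(W)=\tau^{-1/d}(u_j+s_j(\tau W)u_j')$.
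\end{proof}

Fix positive continuous functions $w_a$, $a\in\Lambda$, on $\T$ with
\begin{equation}\label{weights}
\sum_{a\in\Lambda}w_a=1,\qquad w_{-a}(-\theta)=w_a(\theta).
\end{equation}
We also regard them as functions of the first coordinate of $\T^d$. Fix a closed arc $I'\subset I$ of positive length. Let $\lambda$ be normalized Lebesgue measure on
$$\Omega=\{\Theta=(\Theta_1,\dots,\Theta_d)\in(\T^m)^d:\ \Theta_1(1)\in I'\},$$
and put $\pi_a\Theta=-(a\cdot\Theta_1,\dots,a\cdot\Theta_d)\in\T^d$.

Given $a\in\Lambda$, choose $i\ge2$ with $a(i)=\pm1$. Then $\Theta$ is a continuous function $\Theta(x,\omega)$ of $x=\pi_a\Theta$ and of the list $\omega$ of entries $\Theta_j(k)$, $k\ne i$. In these coordinates $d\lambda=dx\,d\omega$. Let $\lambda_{a,x}$ be the image of $d\omega$ under $\Theta(x,\cdot)$. If $b\in\Lambda\setminus\{\pm a\}$, the vector $b-b(i)a(i)a$ is non-zero and its $i$-th coordinate vanishes. Hence
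\begin{equation}\label{noatom}
\text{for $b\ne\pm a$, each coordinate of $\pi_b$ has an atomless law under $\lambda_{a,x}$.}
\end{equation}

Write $v_j(\Theta)$ for the vectors of Lemma \ref{shapes} with $W_i=w_{a_i}(\pi_{a_i}\Theta)$. For small $t>0$ define boxes
$$R_a(\Theta)=\prod_{j=1}^d\big[-\tfrac12|a\cdot v_j(\Theta)|,\tfrac12|a\cdot v_j(\Theta)|\big],\qquad B_a(\Theta,t)=\pi_a\Theta+tR_a(\Theta)\subset\T^d.$$
Then $B_{-a}=-B_a$, and $|B_a(\Theta,t)|=t^dw_a(\pi_a\Theta)$ for every $a\in\Lambda$. Call $\Theta$ \emph{generic} if $b\cdot\Theta_1\ne0$ for all $b\in\Z^m\setminus\{0\}$. Almost every $\Theta$ is generic.

\begin{lemma}\label{packing}
For every $\delta>0$ there are finitely many generic $\Theta^l\in\Omega$ and numbers $0<t_l<\delta$ such that
$$\kappa=\sum_lt_l^d\quad\text{and}\quad M=\sum_l\sum_{a\in\Lambda}1_{B_a(\Theta^l,t_l)}$$
satisfy $|\kappa-1|<\delta$ and $\|M-1\|_{L^1(\T^d)}<\delta$.
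\end{lemma}

\begin{proof}
Call $G\subset\T^d$ elementary if $G=-G$ and $\partial G$ lies in finitely many sets of the form $\{x(j)=\text{const}\}$. For such $G$ and $0<u\le1$ put
$$\rho_G(\Theta)=\prod_{i=1}^d1_G(\pi_{a_i}\Theta),\qquad\rho_{G,a}(x)=\int\rho_G\,d\lambda_{a,x},$$
$$\Delta(G,u)=\big||G|-u\big|+\sum_{a\in\Lambda}\|u^{1-d}\rho_{G,a}-1_G\|_1 .$$
Thus $\Delta(\T^d,1)=0$. The set $G$ will be the part of $\T^d$ not yet covered.

\smallskip
\emph{Claim.} Let $0<u\le1$, $0<\eps<1$, $\eta>0$ and $u'=u\exp(-\eps)$. There is $\eta'>0$ with the following property. If $G$ is elementary and $\Delta(G,u)<\eta'$, there are $0<t<\eta$ and a finite set $\Pi$ of generic points such that, with
$$M_\Pi=\sum_{\Theta\in\Pi}\sum_{a\in\Lambda}1_{B_a(\Theta,t)},\qquad G'=G\cap\{M_\Pi=0\},$$
we have
\begin{equation}\label{step}
\Delta(G',u')<\eta,\qquad|t^d\#\Pi-\eps u|<\eta,\qquad\|M_\Pi-1_{G\setminus G'}\|_1\le\eps^2u .
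\end{equation}

To prove the claim, let $\Pi$ be a Poisson process on $\Omega$ with intensity $\eps u^{1-d}t^{-d}\rho_G\,d\lambda$. Write $\Delta=\Delta(G,u)$. Below, $t\to0$ with $G$ fixed, and the constants in $O(\Delta)$ depend only on $d,u,\eps$. Put $\zeta=u^{1-d}\sum_aw_a\rho_{G,a}$. By \eqref{weights}, $\|\zeta-1_G\|_1\le\Delta$.

For $x\notin\partial G$, the substitution $\pi_a\Theta=x-ts$ gives
\begin{align*}
t^{-d}\int1_{B_a(\Theta,t)}(x)\rho_G(\Theta)\,d\lambda
&=\iint1_{R_a(\Theta(x-ts,\omega))}(s)\,\rho_G(\Theta(x-ts,\omega))\,ds\,d\omega\\
&\longrightarrow w_a(x)\rho_{G,a}(x).
\end{align*}
Dominated convergence applies because $s$ stays in a bounded set and, by \eqref{noatom}, $\rho_G$ is constant near $\Theta(x,\omega)$ for almost every $\omega$.

Take $x_1,\dots,x_r\notin\partial G$ such that the $2r$ points $\pm x_i$ are distinct. For $(a,i)\ne(b,j)$ we have
$$t^{-d}\lambda\{\Theta:\ x_i\in B_a(\Theta,t),\ x_j\in B_b(\Theta,t)\}\longrightarrow0 .$$
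Indeed, if $b=\pm a$ the set is empty for small $t$. Otherwise use the same substitution, noting that $\pi_b\Theta(x_i,\omega)\ne x_j$ for almost every $\omega$. The two limits show that
\begin{equation}\label{poisson}
\begin{gathered}
M_\Pi(x_1),\dots,M_\Pi(x_r)\text{ converge jointly in law to}\\
\text{independent Poisson variables with means }\eps\zeta(x_1),\dots,\eps\zeta(x_r).
\end{gathered}
\end{equation}

Fix $a=\pm a_i$. Then $\rho_{G',a}=1_{G'}Z_t$, where
$$Z_t(x)=\int\rho_G(\Theta)\prod_{j\ne i}1_{\{M_\Pi=0\}}(\pi_{a_j}\Theta)\,d\lambda_{a,x}(\Theta).$$
For almost every $x$ and $\lambda_{a,x}\times\lambda_{a,x}$-almost every $(\Theta,\Theta')$, the points $\pi_b\Theta$ and $\pi_b\Theta'$, $b\ne\pm a$, are all distinct and lie outside $\partial G$. This follows from \eqref{noatom} and from the fact that $\pi_b\ne\pi_{b'}$ $\lambda$-almost everywhere when $b\neq b'$. Computing the first two moments by \eqref{poisson}, we see that for almost every $x$ the variable $Z_t(x)$ tends in mean square to
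$$Z(x)=\int\rho_G(\Theta)\prod_{j\ne i}\exp\big(-\eps\zeta(\pi_{a_j}\Theta)\big)\,d\lambda_{a,x}(\Theta).$$
Since $0\le Z_t\le 1$, we get $\Ex\|Z_t-Z\|_1\to0$. Moreover
$$\|Z-\exp(-\eps(d-1))\rho_{G,a}\|_1\le\sum_{j\ne i}\int\rho_G\,|\zeta\circ\pi_{a_j}-1|\,d\lambda\le d\Delta .$$
Consequently
$$\Ex\|(u')^{1-d}\rho_{G',a}-1_{G'}\|_1\le\Ex\|(u')^{1-d}Z_t-1_G\|_1=O(\Delta)+o(1).$$
In the same way \eqref{poisson} shows that $|G'|$ tends in mean square to $\int_G\exp(-\eps\zeta)=u'+O(\Delta)$. The number $\#\Pi$ is a Poisson variable, so $t^d\#\Pi$ tends in mean square to $\eps u^{1-d}\int\rho_{G,a}=\eps u+O(\Delta)$. Thus the first two quantities in \eqref{step} have expectation $O(\Delta)+o(1)$. As $M_\Pi\ge1_{G\setminus G'}$, the third has expectation
$$\eps\int\zeta-|G|+\Ex|G'|=u\big(\eps-1+\exp(-\eps)\big)+O(\Delta)+o(1),$$
which is at most $\eps^2u/2+O(\Delta)+o(1)$. If $\Delta$ and then $t$ are small enough, Markov's inequality shows that \eqref{step} holds with positive probability. The claim is proved.

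\smallskip
The set $G'$ is again elementary. Starting from $G=\T^d$, apply the claim $K$ times, with $u=\exp(-k\eps)$ for $k=0,\dots,K-1$. The tolerances are chosen backwards from the last step, all at most $\eta$. The union of the $K$ families satisfies
$$\|M-1\|_1\le\frac{\eps^2}{1-\exp(-\eps)}+\exp(-K\eps)+\eta,\qquad
\Big|\kappa-\eps\,\frac{1-\exp(-K\eps)}{1-\exp(-\eps)}\Big|\le K\eta .$$
Choose $\eps$ small, then $K$ large, then $\eta$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
We first keep the weights \eqref{weights} fixed and obtain (i), (ii) and
\begin{equation}\label{model}
\big\||\chi_a^\sharp|-w_a^{-1/2}1_{E_a}\big\|_2\longrightarrow0,\qquad a\in\Lambda.
\end{equation}
Take a small $\delta$ and the family given by Lemma \ref{packing}, and write $B_a^l=B_a(\Theta^l,t_l)$. For a large integer $L$ we form one block of points for each $l$. Put $L_1=\dots=L_{d-1}=L$ and $L_d=\lfloor t_l^dL\rfloor$. The block has length $N_l=L_1\cdots L_d$, and its point of index $n_1+n_2L+\dots+n_dL^{d-1}$, where $0\le n_j<L_j$, is
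$$\sum_{j=1}^d\Big(n_j\Theta_j^l+t_l\,\frac{n_j(n_j-L_j)}{2L_j}\,v_j(\Theta^l)\Big)\in\T^m .$$
Let $y_0,\dots,y_{N-1}$ be the concatenation of the blocks, so that $N\sim\kappa L^d$ as $L\to\infty$. If block $l$ starts at index $s_l$, then for every $a\in\Z^m$
\begin{equation}\label{product}
\chi_a^\sharp(\theta)=\sum_le(s_l\theta)\sqrt{\frac{N_l}N}\,\prod_{j=1}^d\Gamma_{L_j}\big(L^{j-1}\theta+a\cdot\Theta_j^l;\ t_l\,a\cdot v_j(\Theta^l)\big).
\end{equation}

Put $\theta=0$, apply the first part of Lemma \ref{chirp} to the factor $j=1$, and bound the other factors trivially. We get $N^{-1/2}\chi_a^\sharp(0)\to0$ for $a\ne0$, and Weyl's criterion gives (i). For all but $o(N)$ indices, passing to the next index changes only $n_1$. The increment of $y_n$ is then $\Theta_1^l+O(\delta)$, so (ii) holds when $\delta$ is small.

Let $\iota_L(\theta)=(\theta,L\theta,\dots,L^{d-1}\theta)$. Each coordinate of $\iota_L$ preserves measure. Testing against characters shows that the image of Haar measure under $\iota_L$ tends weakly to Haar measure on $\T^d$. Let $a\in\Lambda$. By Lemma \ref{chirp}, the modulus of the $l$-th term of \eqref{product} differs from
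$$\big(\kappa w_a(\pi_a\Theta^l)\big)^{-1/2}\,1_{B_a^l}\circ\iota_L$$
by a function tending to $0$ in measure. Define
$$\varphi_a=1_{\{M=1\}}\sum_l\big(\kappa w_a(\pi_a\Theta^l)\big)^{-1/2}1_{B_a^l},\qquad E_a=\{\varphi_a\circ\iota_L>0\}.$$
The sets $E_a$ are disjoint. On $E_a$ only one box contains $\iota_L(\theta)$, so $(|\chi_a^\sharp|-\varphi_a\circ\iota_L)1_{E_a}\to0$ in measure. These functions are bounded in $L^2$, so they also tend to $0$ in $L^1$. Since $\|\chi_a^\sharp\|_2=1$, expanding the square gives
$$\big\||\chi_a^\sharp|-\varphi_a\circ\iota_L\big\|_2^2\longrightarrow1-\int\varphi_a^2
=\sum_l\frac{|B_a^l\cap\{M\ge2\}|}{\kappa w_a(\pi_a\Theta^l)}\le\frac{2\|M-1\|_1}{\kappa\min w_a}=O(\delta).$$
The boxes have diameter $O(\delta)$, and the first coordinate of $\iota_L(\theta)$ is $\theta$. Hence $\varphi_a\circ\iota_L-w_a^{-1/2}1_{E_a}$ is uniformly small when $\delta$ is small. For large $L$ the complement of $\bigcup E_a$ has measure less than $\delta$, and we add it to one of the $E_a$. Thus the upper limit of the norm in \eqref{model}, as $L\to\infty$, tends to $0$ with $\delta$.

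Since $N\sim\kappa L^d$, every large length is reached by appending $o(N)$ arbitrary points, which affects none of these conclusions. Letting $\delta\to0$ slowly enough as $N\to\infty$ gives (i), (ii) and \eqref{model}. For (i) only countably many characters have to be checked.

Finally, for $\tau>0$ take $w_a=(|c_a|^2+\tau)/(C^2+2d\tau)$, which satisfies \eqref{weights}. The first half of (iii) follows from \eqref{model}. Multiplying the function in \eqref{model} by $(|c_a|^2+\tau)^{1/2}$, we also get
$$\limsup_{N\to\infty}\big\||c_a\chi_a^\sharp|-C1_{E_a}\big\|_2\le\sqrt\tau+\sqrt{2d\tau}.$$
Let $\tau\to0$ slowly enough as $N\to\infty$.
\end{proof}

\section{Flat Polynomials with Non-negative Coefficients}

A trigonometric polynomial on $\T^m$ will be called admissible if it is real valued and all its frequencies are admissible.

\begin{lemma}\label{colour}
Let $D\ge2$ and $\delta>0$. For large $m$ there is a map $\psi:\T^m\to\Z/D\Z$, not depending on $y(1)$, with the following properties. Its level sets are finite unions of boxes and have measure $1/D$. For every arc $J$ and every $k$, the function $1_J(y(1))(1_{\{\psi=k\}}(y)-1/D)$ is within $\delta$ in $L^2$ of an admissible polynomial.
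\end{lemma}

\begin{proof}
Put $\psi(y)=\lfloor Dy(2)\rfloor+\sum_{i=3}^m1_{[0,1/2)}(y(i))\bmod D$. The first term makes $\psi$ uniformly distributed. We have
$$1_{\{\psi=k\}}-\frac1D=\frac1D\sum_{j=1}^{D-1}e\big(j(\psi-k)/D\big).$$
Each $e(j\psi/D)$ is a product of unimodular functions of single coordinates. For $i\ge3$, the first Fourier coefficient of the $i$-th factor has modulus $|e(j/D)-1|/\pi\ge c$, where $c>0$ depends only on $D$. So the squared moduli of the Fourier coefficients of $e(j\psi/D)$ at non-admissible frequencies sum to at most $(1-c^2)^{m-2}$. Multiplication by $1_J(y(1))$ does not increase this sum. Take $m$ large and keep a large finite symmetric set of admissible frequencies.
\end{proof}

A set of integers is \emph{$H$-separated} if distinct elements differ by at least $H$. The first coordinate of the torus serves to produce such sets. Given an integer $H\ge2$, we shall use Proposition \ref{key} with
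\begin{equation}\label{window}
\beta=\frac1{H+1},\qquad I=\Big(\beta,\frac1H\Big),\qquad W(y)=\beta^{-1/2}1_{[0,\beta)}(y(1)).
\end{equation}
If $y_n(1)\in[0,\beta)$ and the next $H-1$ increments of the first coordinate lie in $I$, then $y_{n+i}(1)\in(\beta,1)$ for $1\le i<H$. So by (ii), deleting $o(N)$ elements of $\{n:y_n(1)\in[0,\beta)\}$ leaves an $H$-separated set, which we call $\cN$. By (i), $\#\cN\sim\beta N$.

\begin{proposition}\label{gaps}
Let $h,K\ge1$ be integers and let $\delta>0$. There is an $h$-separated set $A$ of $q\ge2$ non-negative integers such that $h+\max A\le(h+K+2)q$, and such that $P(\theta)=q^{-1/2}\sum_{n\in A}e(n\theta)$ satisfies
$$\big\|(|P|-1)1_{\{\|\theta\|\ge\eta\}}\big\|_2\le2\cos^K(\pi\eta)+\delta\qquad\text{for all }0<\eta<\tfrac12 .$$
\end{proposition}

\begin{proof}
Use \eqref{window} with $H=h+K$, and let $D=2^K$. For $0\le k<D$ let $s_k\in[0,K]$ be the sum of the binary digits of $k$. Put
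$$b(\theta)=\frac1D\sum_ke(s_k\theta)=\Big(\frac{1+e(\theta)}2\Big)^K .$$
By Lemma \ref{colour} there are $\psi$ and admissible polynomials $G_k$ such that the functions $F_k=W1_{\{\psi=k\}}$ satisfy $\|F_k-W/D-G_k\|_2<\delta/(3D)$. Apply Proposition \ref{key} to a set $\Lambda$ containing the frequencies of all the $G_k$, with
$$c_a(\theta)=\sum_ke(s_k\theta)\widehat G_k(a).$$
This is allowed because $c_{-a}(-\theta)=\overline{c_a(\theta)}$. For each $\theta$, the number $C(\theta)=\|\sum_ke(s_k\theta)G_k\|_{L^2(\T^m)}$ is within $\delta/3$ of
$$\big\|W\cdot\big(e(s_\psi\theta)-b(\theta)\big)\big\|_{L^2(\T^m)}=\sqrt{1-|b(\theta)|^2}.$$

Let $A=\{n+s_{\psi(y_n)}:n\in\cN\}$. This set is $h$-separated, it has $q\sim N/(h+K+1)$ elements, and $\max A\le N+K$. This gives the bound on $\max A$ for large $N$. In $L^2(\T)$ we have
$$P=\sum_ke(s_k\theta)F_k^\sharp+o(1)=bW^\sharp+\sum_ac_a\chi_a^\sharp+Q,\qquad\|Q\|_2\le\delta/3+o(1).$$
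Here $\|W^\sharp\|_2\to1$ and $|\sum_ac_a\chi_a^\sharp|\to C$ in $L^2$. On $\{\|\theta\|\ge\eta\}$, both $|b|$ and $1-\sqrt{1-|b|^2}$ are at most $\cos^K(\pi\eta)$. The norm to be estimated is therefore at most $2\cos^K(\pi\eta)+2\delta/3+o(1)$, uniformly in $\eta$.
\end{proof}

For non-singular transformations we need prescribed weights, and matrices in place of single polynomials. Let $\cV,\cV'$ be finite sets. Let $\cE$ be a finite set of edges $\alpha$, each having a source $s(\alpha)\in\cV$, a range $r(\alpha)\in\cV'$ and a weight $p_\alpha>0$. Assume that $\sum_{s(\alpha)=v}p_\alpha=1$ for each $v\in\cV$. For vector valued functions, $|\cdot|$ is the pointwise Euclidean norm. A \emph{real row} is a row vector of trigonometric polynomials on $\T$ with real Fourier coefficients.

\begin{proposition}\label{matrix}
Let $g=(g_v)_{v\in\cV}$ be a real row, let $h\ge1$ be an integer and let $\delta>0$. For every large $q$ there are integers $n(\alpha,i)\ge0$, $\alpha\in\cE$, $1\le i\le q$, such that $|n(\alpha,i)-n(\alpha',i')|\ge h$ whenever $(\alpha,i)\ne(\alpha',i')$ and $r(\alpha)=r(\alpha')$, and such that the matrix
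$$P_{vw}(\theta)=\sum_{s(\alpha)=v,\ r(\alpha)=w}\ \sum_{i=1}^q\sqrt{\frac{p_\alpha}q}\;e(n(\alpha,i)\theta)$$
has the following properties.
\begin{enumerate}[\rm(a)]
\item $\big\||gP|-|g|\big\|_2<\delta$.
\item There are a non-zero real row $g'=(g'_w)_{w\in\cV'}$ and trigonometric polynomials $\phi_v$ such that $\|g'-gP\|_2<\delta$ and $\|P_v-\phi_vg'\|_2<\delta$ for each row $P_v$ of $P$.
\end{enumerate}
\end{proposition}

\begin{proof}
Use \eqref{window} with $H=h+1$. Let $D$ be large and identify $\cE$ with a subset of $\Z/D\Z$. The constants in $O(D^{-1/2})$ will depend only on $g$ and the weighted edges. Take a torus which has, besides its first coordinate, a separate group of coordinates for each $w\in\cV'$. This group carries a copy $\psi_w$ of the map of Lemma \ref{colour}. Put
$$F_\alpha=\sqrt D\,W1_{\{\psi_{r(\alpha)}=\alpha\}}.$$
The $F_\alpha$ with a given range are orthonormal. Apply the lemma to $F_\alpha-D^{-1/2}W$. If the groups are large enough, we get admissible polynomials $G_\alpha$ with $\|F_\alpha-G_\alpha\|_2\le2D^{-1/2}$, where $G_\alpha$ involves only the first coordinate and the group $r(\alpha)$.

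Let $\Lambda_w$ be the set of frequencies of the $G_\alpha$ with $r(\alpha)=w$. These sets are disjoint, because a vector of $\Lambda_w$ has an entry $\pm1$ in group $w$ and vanishes in the other groups. Apply Proposition \ref{key} with
$$\Lambda=\bigcup_w\Lambda_w,\qquad c_a(\theta)=\sum_\alpha\sqrt{p_\alpha}\,g_{s(\alpha)}(\theta)\widehat G_\alpha(a),\qquad N=qD/\beta.$$
We have
$$C(\theta)^2=\sum_w\Big\|\sum_{r(\alpha)=w}\sqrt{p_\alpha}\,g_{s(\alpha)}(\theta)G_\alpha\Big\|_2^2 .$$
With $F_\alpha$ in place of $G_\alpha$ the right side equals $|g(\theta)|^2$. Hence $C=|g|+O(D^{-1/2})$ uniformly.

The set $\{n\in\cN:\psi_{r(\alpha)}(y_n)=\alpha\}$ has $q+o(q)$ elements. Make this number exactly $q$ by deleting elements or by adding new, large and widely separated integers. Call the resulting elements $n(\alpha,i)$. The separation condition holds, and in $L^2(\T)$, as $q\to\infty$,
$$\frac1{\sqrt q}\sum_ie(n(\alpha,i)\theta)=F_\alpha^\sharp+o(1)=G_\alpha^\sharp+O(D^{-1/2})+o(1).$$
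Let $E_w=\bigcup_{a\in\Lambda_w}E_a$. Up to errors of the same size, $(gP)_w$ equals $\sum_{a\in\Lambda_w}c_a\chi_a^\sharp$. So by (iii)
\begin{equation}\label{columns}
\big\||(gP)_w|-|g|1_{E_w}\big\|_2+\sum_v\|P_{vw}1_{\T\setminus E_w}\|_2=O(D^{-1/2})+o(1).
\end{equation}
This proves (a) when $D$ and then $q$ are large.

For (b), order $\cV'$ and let $w(\theta)$ be the first $w$ which maximizes $\sum_v|P_{vw}(\theta)|^2$. Then $w(-\theta)=w(\theta)$. Obtain $P^\circ(\theta)$ from $P(\theta)$ by replacing every column except column $w(\theta)$ by zero. By \eqref{columns} and the maximality, we may assume that $\|P_v-P_v^\circ\|_2<\delta/3$ for all $v$ and that $\|gP-gP^\circ\|_2<\delta/3$.

Let $z$ be the entry of $(gP^\circ)(\theta)$ in position $w(\theta)$; the other entries vanish. Replace $z$ by $z+\frac\delta3z/|z|$, or by $\delta/3$ if $z=0$, and call the new vector $g^\circ(\theta)$. Then $g^\circ$ is bounded, $|g^\circ|\ge\delta/3$, and $g^\circ(-\theta)=\overline{g^\circ(\theta)}$. Also $P_v^\circ=\phi_v^\circ g^\circ$ for bounded measurable scalar functions $\phi_v^\circ$. First approximate each $\phi_v^\circ$ in $L^2$ by a trigonometric polynomial $\phi_v$, so that $\|P_v^\circ-\phi_vg^\circ\|_2<\delta/3$. Then take for $g'$ a sufficiently long partial sum of the Fourier series of $g^\circ$.
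\end{proof}

\section{The Transformation $T$ and its Unitary Operator}

We describe cutting and stacking in a form which allows several stacks at each stage. A \emph{diagram} consists of finite vertex sets $\cV_k$, $k\ge0$, with $\cV_0$ a single point, and of weighted edge sets $\cE_k$ from $\cV_{k-1}$ to $\cV_k$ as in Section 3. Every vertex of $\cV_k$, $k\geq1$, is required to be the range of an edge. Let $Y$ be the space of infinite paths $x=(x_1,x_2,\dots)$. Its Markov measure $\nu$ gives the cylinder $[\gamma]$ of a path $\gamma=(\alpha_1,\dots,\alpha_k)$ the mass $p_\gamma=\prod p_{\alpha_i}$. Two paths are \emph{tail equivalent} if they agree from some level on.

Suppose we are given integer labels $n(\alpha)\ge0$ and integers $h_0=1,h_1,h_2,\dots$ satisfying, for each $k\ge1$:
\begin{enumerate}[(L1)]
\item the labels of distinct edges of $\cE_k$ with the same range differ by at least $h_{k-1}$;
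\item $h_k\ge h_{k-1}+\max_{\alpha\in\cE_k}n(\alpha)$;
\item among the edges leaving any one vertex of $\cV_{k-1}$, the maximal edges have total weight at most $1/2$, and so do the minimal edges.
\end{enumerate}
Here an edge is maximal (minimal) if it has the largest (smallest) label among the edges with its range.

Let $x,x'$ be tail equivalent, with last difference at a level $j>k\ge0$. By (L1) and (L2),
\begin{equation}\label{sep}
\Big|\sum_{i>k}\big(n(x_i')-n(x_i)\big)\Big|\ge h_{j-1}-\sum_{k<i<j}\max_{\alpha\in\cE_i}n(\alpha)\ge h_k,
\end{equation}
and the sum has the sign of $n(x'_j)-n(x_j)$. In particular $c(x,x')=\sum_{i\ge1}(n(x_i')-n(x_i))$ maps the class of $x$ injectively into $\Z$. By (L3), almost every path has infinitely many non-maximal and infinitely many non-minimal edges. We discard the other paths, which form a tail invariant null set. Every $x$ then has a successor $Sx$, at which $c(x,\cdot)$ takes its least positive value, and likewise a predecessor. The map $S$ is invertible and non-singular, and its orbits are the tail classes.

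Let $T$ be the tower over $S$ with height $c(x,Sx)$. Thus
$$X=\{(x,i):x\in Y,\ 0\le i<c(x,Sx)\},$$
$\mu$ is the restriction of $\nu$ times counting measure, and $T$ raises $i$ by one, except that it sends the top point over $x$ to $(Sx,0)$. We identify $Y$ with $Y\times\{0\}$. For $x,x'\in Y$ we have $T^nx=x'$ exactly when $x,x'$ are tail equivalent and $c(x,x')=n$. If the tail relation is ergodic, so is $T$.

Write $V=U_T^{-1}$. For a trigonometric polynomial $\phi=\sum\phi_ne(n\theta)$ put $\phi(V)=\sum\phi_nV^n$. The spectral measure $\sigma_f$ is defined by $(V^nf,f)=\int e(n\theta)\,d\sigma_f$.

Let $n(\gamma)$ be the sum of the labels along a finite path $\gamma$. If $\gamma$ and $\gamma'$ end at the same vertex $v$, then $T^{n(\gamma')-n(\gamma)}$ maps $[\gamma]$ onto $[\gamma']$ with constant derivative $p_{\gamma'}/p_\gamma$. So the unit vector
$$f_v=V^{-n(\gamma)}\big(p_\gamma^{-1/2}1_{[\gamma]}\big)$$
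depends only on $v$. For $v\in\cV_{k-1}$ and $w\in\cV_k$ put
$$P^k_{vw}(\theta)=\sum_{s(\alpha)=v,\ r(\alpha)=w}\sqrt{p_\alpha}\,e(n(\alpha)\theta).$$

\begin{lemma}\label{basic}
The vectors $f_v$ have the following properties.
\begin{enumerate}[\rm(a)]
\item $f_v=\sum_{w\in\cV_k}P^k_{vw}(V)f_w$ for $v\in\cV_{k-1}$.
\item If $v,w\in\cV_k$ and $|n|<h_k$, then $V^nf_v$ and $f_w$ have disjoint supports unless $n=0$ and $v=w$.
\item The vectors $V^nf_v$, over all $n\in\Z$ and all vertices $v$, span a dense subspace of $L^2(X,\mu)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), split a cylinder according to its next edge. For (b), let $\gamma,\gamma'$ end at $v,w$. If the supports meet, there are tail equivalent $x\in[\gamma]$ and $x'\in[\gamma']$ with $\sum_{i>k}(n(x_i')-n(x_i))=n$. By \eqref{sep} they agree beyond level $k$, so $n=0$ and $v=w$. Part (c) holds because cylinders generate the Borel sets of $Y$ and the translates of $Y$ cover $X$.
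\end{proof}

We shall use three known results on orbit equivalence; see \cite{DS} for a survey.
\begin{enumerate}[(O1)]
\item Any two ergodic transformations of type $\mathrm{II}_1$ are orbit equivalent, and so are any two of type $\mathrm{II}_\infty$ (Dye's theorem \cite{Dye} and its infinite measure form).
\item An ergodic transformation of type $\mathrm{III}$ is orbit equivalent to every ergodic transformation with an isomorphic associated flow (Krieger \cite{Kr}).
\item Every ergodic transformation of type $\mathrm{III}$ is orbit equivalent to a Markov odometer. That is, its orbit relation is isomorphic, modulo null sets, to the tail relation of a diagram with its Markov measure (Dooley and Hamachi \cite{DH}).
\end{enumerate}
The associated flow is the action of $\R$ on the invariant functions of the Maharam extension of the orbit relation. It does not change when the relation is restricted to a set of positive measure. Nor does it change when we take the product with an ergodic probability preserving relation, since an invariant function cannot depend on the added coordinate.

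\section{Rank One Transformations and Odometers with Lebesgue Spectrum}

In this section each $\cV_k$ is a single point and all weights are at most $1/2$. Then (L3) holds, $\nu$ is a non-atomic product measure, and $T$ is ergodic by the zero-one law. We write $f_k$ and $P_k$ for $f_v$ and $P^k$. The product formula in the next proof is the usual generalized Riesz product \cite{Bo,CN}.

\begin{lemma}\label{riesz}
Suppose that for every $0<\eta<1/2$
\begin{equation}\label{summable}
\sum_{k\ge1}h_{k-1}\big\|(|P_k|-1)1_{\{\|\theta\|\ge\eta\}}\big\|_2<\infty .
\end{equation}
Then $T$ has simple Lebesgue spectrum. If \eqref{summable} also holds for $\eta=0$, then $U_T$ has no non-zero fixed vector.
\end{lemma}

\begin{proof}
Fix $k\ge0$ and put $R_n=P_{k+1}\cdots P_n$, so that $f_k=R_n(V)f_n$. By \eqref{sep} and (L2), the terms of the expanded product have distinct frequencies in $[0,h_n)$. Hence $\|R_n\|_2=1$, $|R_n|^2\le h_n$, and the coefficients of $R_n$ are at most $2^{-(n-k)/2}$.

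Expand $(V^jR_n(V)f_n,R_n(V)f_n)$ and use Lemma \ref{basic}(b). The result differs from $\int e(j\theta)|R_n|^2d\theta$ only through pairs of frequencies $i,i'$ with $|j+i-i'|\ge h_n$. There are at most $j^2$ such pairs, and each contributes at most $2^{-(n-k)}$. Therefore $\sigma_{f_k}$ is the weak limit of $|R_n|^2d\theta$.

By the Cauchy--Schwarz inequality,
$$\int_{\|\theta\|\ge\eta}\big||R_{n+1}|^2-|R_n|^2\big|\,d\theta\le2h_n\big\|(|P_{n+1}|-1)1_{\{\|\theta\|\ge\eta\}}\big\|_2 .$$
So $|R_n|^2$ converges in $L^1$ on each set $\{\|\theta\|\ge\eta\}$. Also $\sum_n\big||P_n|-1\big|<\infty$ almost everywhere, and each $P_n$ has finitely many zeros, so the limit is positive almost everywhere. Thus $\sigma_{f_k}$ is equivalent to Lebesgue measure on $\T\setminus\{0\}$. If $\eta=0$ is allowed, it has no atom at $0$.

Since $P_k(0)>0$, it follows that $P_k\ne0$ almost everywhere for $\sigma_{f_k}$. Hence $f_{k-1}=P_k(V)f_k$ and $f_k$ generate the same cyclic subspace. By Lemma \ref{basic}(c), $f_0$ is cyclic. A possible atom of $\sigma_{f_0}$ at $0$ corresponds exactly to the fixed vectors.
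\end{proof}

\begin{proof}[Proof of Theorem \ref{rankone}]
Start with $h_0=1$. Given $h_{k-1}$, apply Proposition \ref{gaps} with
$$h=h_{k-1},\qquad K=K_k=\big\lceil\sqrt{h_{k-1}}\,\big\rceil,\qquad\delta=h_{k-1}^{-2}.$$
We obtain a set $A_k$ of $q_k$ elements. Let $\cE_k$ consist of $q_k$ edges of weight $1/q_k$, labelled by the elements of $A_k$, and put $h_k=h_{k-1}+\max A_k$. Then (L1) and (L2) hold, and $h_k\ge2h_{k-1}$. The $k$-th term of \eqref{summable} is at most $2h_{k-1}\cos^{K_k}(\pi\eta)+h_{k-1}^{-1}$. The series converges, so $T$ has simple Lebesgue spectrum.

The weights at each level are equal, so $T$ preserves $\mu$. The support $B_k$ of $f_k$ has measure $(q_1\cdots q_k)^{-1}$. By Lemma \ref{basic}, the sets $T^jB_k$, $0\le j<h_k$, form a stack, and $B_{k-1}=\bigcup_{n\in A_k}T^nB_k$. So each level of one stack is a union of levels of the next. The cylinders of length $k$ are among the levels of the $k$-th stack. This stack contains all points above $x\in Y$ as soon as $x$ and $Sx$ agree beyond level $k$. Hence the stacks increase to $X$ and their levels generate its $\sigma$-algebra, so $T$ is of rank one. Finally,
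$$\mu(X)=\lim_{k\to\infty}\frac{h_k}{q_1\cdots q_k}\le\prod_{k\ge1}\Big(1+\frac{K_k+2}{h_{k-1}}\Big)<\infty,$$
and we normalize $\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{odometer}]
In the type $\mathrm{III}$ case, let $p^k=(p^k_\alpha)$ be the law of the $k$-th digit of the given odometer. In the type $\mathrm{II}_\infty$ case, let each $p^k$ be the vector with the single entry $1$.

Given $h_{k-1}$, put $\delta_k=2^{-k}/h_{k-1}$. Apply Proposition \ref{matrix}(a) with one vertex on each side, weights $p^k$, $g=1$ and $h=1$. We get $q_k\ge2$ and a polynomial $Q_k$ with non-negative frequencies such that $\||Q_k|-1\|_2<\delta_k$. Its non-zero coefficients are the numbers $(p^k_\alpha/q_k)^{1/2}$, each repeated $q_k$ times.

Choose any $m_k\ge\deg Q_k+2$. Call a digit $i\in\{0,\dots,m_k-1\}$ occupied if $\widehat Q_k(i)\ne0$. Give an occupied digit the weight $(1-\delta_k^2)\widehat Q_k(i)^2$, and divide the remaining weight $\delta_k^2$ equally among the other digits. Let $\cE_k$ be the set of digits, with labels $n(i)=ih_{k-1}$, and put $h_k=m_kh_{k-1}$. Then (L1)--(L3) hold and $c(x,Sx)=1$, so $T=S$ is a product odometer. By Parseval's identity, $\|P_k(\theta)-Q_k(h_{k-1}\theta)\|_2\le2\delta_k$. So \eqref{summable} holds with $\eta=0$. Hence $T$ has simple Lebesgue spectrum and no equivalent finite invariant measure.

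The set of points all of whose digits are occupied has measure $\prod(1-\delta_k^2)>0$. Restrict the orbit relation to this set and normalize the measure. We obtain the product of the tail relation of $\bigotimes p^k$ with the tail relation of the uniform measure on $\prod\{1,\dots,q_k\}$. In the first case $T$ therefore has the same associated flow as the given odometer, and (O2) applies. In the second case the restricted relation preserves a probability. So $T$ has an equivalent $\sigma$-finite invariant measure, which must be infinite, and (O1) applies.
\end{proof}

\section{Lebesgue Spectrum in an Arbitrary Orbit Equivalence Class}

With several stacks, simplicity of the spectrum is no longer automatic. We build a cyclic vector by small corrections while keeping control of its spectral density. A scheme of this kind is also used in \cite{OB}.

\begin{proof}[Proof of Theorem \ref{orbit}]
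Types $\mathrm{II}_1$ and $\mathrm{II}_\infty$ are covered by (O1) and Theorems \ref{rankone} and \ref{odometer}. Let $T_0$ be of type $\mathrm{III}$, and represent it by a diagram $(\cV_k,\cE_k)$ as in (O3). We shall replace each edge $\alpha\in\cE_k$ by $q_k\ge2$ parallel edges $(\alpha,i)$ of weight $p_\alpha/q_k$, and label the new diagram so that (L1) and (L2) hold. At most one copy of each edge is then maximal and at most one is minimal, so (L3) holds too. The new tail relation is the product of the old one with an ergodic probability preserving relation. The resulting $T$ is therefore ergodic and, by (O2), orbit equivalent to $T_0$.

We choose $q_k$, the labels, $h_k$ and non-zero real rows $g^k=(g^k_v)_{v\in\cV_k}$ by induction. Start with $h_0=1$ and $g^0=1$. At stage $k\ge1$, let $N_k$ be the number of paths of length $k-1$ in the new diagram. Let $M_k\ge1$ bound the supremum norms of all the polynomials $\phi_v$ chosen at earlier stages. Choose
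\begin{equation}\label{delta}
0<\delta_k\le\frac{2^{-k}}{M_kN_k}
\end{equation}
so small that every real function within $2\delta_k$ of $|g^{k-1}|$ in $L^2$ is at least $(1-2^{-k})|g^{k-1}|$ outside a set of measure $2^{-k}$. This is possible because $|g^{k-1}|>0$ almost everywhere.

Proposition \ref{matrix}, applied to $\cE_k$, $g^{k-1}$, $h_{k-1}$ and $\delta_k$, gives $q_k$, the labels, the row $g^k$ and polynomials $\phi_v$, $v\in\cV_{k-1}$, with
\begin{equation}\label{three}
\|g^k-g^{k-1}P^k\|_2<\delta_k,\qquad\|P^k_v-\phi_vg^k\|_2<\delta_k,\qquad\big\||g^k|-|g^{k-1}|\big\|_2<2\delta_k .
\end{equation}
Let $d_k$ bound the absolute values of the frequencies occurring in $g^k$, $g^{k-1}P^k$, $P^k$ and all the $\phi_vg^k$. Choose $h_k>2d_k+k$ satisfying (L2). This completes the induction and defines $T$.

For a row $g$ of trigonometric polynomials indexed by $\cV_k$, put $J_kg=\sum_vg_v(V)f_v$. Lemma \ref{basic}(a) gives $J_kg=J_{k+1}(gP^{k+1})$. If the frequencies of $g$ are bounded by $d_k$, Lemma \ref{basic}(b) gives
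\begin{equation}\label{isometry}
(V^nJ_kg,J_kg)=\int e(n\theta)|g(\theta)|^2d\theta,\qquad|n|\le k .
\end{equation}
Put $\xi_k=J_kg^k$. By \eqref{three} and \eqref{isometry} with $n=0$,
$$\|\xi_k-\xi_{k-1}\|<\delta_k,\qquad\|f_v-\phi_v(V)\xi_k\|<\delta_k\quad(v\in\cV_{k-1}).$$
So $\xi_k$ converges to a vector $\xi$.

By \eqref{three}, $|g^k|$ converges in $L^2(\T)$ to a function $\rho$. By the Borel--Cantelli lemma, for almost every $\theta$ we have $|g^k(\theta)|\ge(1-2^{-k})|g^{k-1}(\theta)|>0$ for all large $k$. Hence $\rho>0$ almost everywhere. Taking $g=g^k$ in \eqref{isometry} and letting $k\to\infty$, we find that $\sigma_\xi=\rho^2d\theta$. This measure is equivalent to Lebesgue measure.

It remains to show that the closed span $Z$ of the vectors $V^n\xi$, $n\in\Z$, is the whole space. The sequence $N_k$ is non-decreasing. So for $v\in\cV_{k-1}$, \eqref{delta} gives
$$\|f_v-\phi_v(V)\xi\|\le\delta_k+\|\phi_v\|_\infty\sum_{j>k}\delta_j\le\frac{2^{1-k}}{N_k}.$$
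Fix a vertex $u$. For large $k$, Lemma \ref{basic}(a) expresses $f_u$ as a combination of at most $N_k$ vectors $V^nf_v$, $v\in\cV_{k-1}$, with coefficients in $[0,1]$. Its distance from $Z$ is therefore at most $2^{1-k}$. Hence $f_u\in Z$, and $Z=L^2(X,\mu)$ by Lemma \ref{basic}(c).
\end{proof}

\medskip
\noindent{\bf Remarks}
\begin{enumerate}[1)]
\item The transformation of Theorem \ref{rankone} is mixing, by the Riemann--Lebesgue lemma. Mixing rank one transformations have minimal self-joinings \cite{Ki}. So this example has no non-trivial proper factor and commutes only with its powers.

\item With one edge and $g=1$, Proposition \ref{matrix}(a) gives
$$\lim_{q\to\infty}\ \sup_{A\subset\Z,\ \#A=q}\ \frac1{\sqrt q}\int_\T\Big|\sum_{n\in A}e(n\theta)\Big|\,d\theta=1 .$$
Bourgain \cite{Bo} asked whether this ratio stays away from $1$ for $q\ge2$, and Aistleitner \cite{Ai} obtained the asymptotic lower bound $\sqrt\pi/2$. That it can approach $1$ is stated in \cite{A1,A2}, with an unrelated argument based on Singer sets. An almost everywhere convergent subsequence gives the flat polynomials asked for in \cite[Remark 2]{AN}, where their relevance to simple Lebesgue spectrum is pointed out.

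\item Banach's question, as recorded in \cite[p.~76]{Ul}, concerns the real line. With its invariant measure, the type $\mathrm{II}_\infty$ odometer of Theorem \ref{odometer} is isomorphic to a conservative ergodic map of $\R$ preserving Lebesgue measure. The iterates of one function under this map form an orthonormal basis of $L^2(\R)$.

\item In the proof of Theorem \ref{odometer} the integers $m_k$ can be as large as we like. For large $m_k$ the digit weights $p_{i,k}$ satisfy $\sum_{i\ne j}\sqrt{p_{i,k}p_{j,k}}\ge\delta_k^2m_k/2-1$. So the series $\sum_k(\sum_{i\ne j}\sqrt{p_{i,k}p_{j,k}})^2/(m_k-1)$ can diverge for an odometer with Lebesgue spectrum. The singularity criterion stated without proof in \cite[Remark 2]{AN} therefore needs a further hypothesis.

\item The proof of Theorem \ref{rankone} gives no useful bound on the cutting numbers $q_k$. Some growth is necessary, since the spectrum is singular when $\sum q_k^{-2}=\infty$ \cite{KR}. We have not determined how slow this growth can be.
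\end{enumerate}

\end{document}
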